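\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs,bm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{introthm}{Theorem}
\newtheorem{prp}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Zh}{\widehat{\mathbb Z}^p}
\newcommand{\Ss}{\mathscr S}
\newcommand{\Sb}{\overline{\mathscr S}}
\newcommand{\bL}{\bm L}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\disc}{disc}
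\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title[A uniform Tate conjecture for K3 surfaces]{A uniform Tate conjecture for K3 surfaces in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a finitely generated field of odd characteristic $p$. We show that the Tate conjecture for K3 surfaces over $k$ holds modulo every integer prime to $p$, up to a kernel and cokernel whose orders are bounded in terms of $k$ alone. This follows from a uniform bound for the prime-to-$p$ part of the Brauer group, and we obtain a similar bound for the discriminant of the Picard lattice. The proof compares two estimates for curves in an orthogonal Shimura variety modulo $p$. One comes from a theta series of special divisors. The other is an Arakelov inequality, valid after a $p$-power isogeny.
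\end{abstract}

\maketitle

\section*{Introduction}

Our main result says that the Tate conjecture for K3 surfaces holds with finite coefficients, up to an error that depends only on the ground field.

\begin{introthm}\label{thm:main}
Let $k$ be a finitely generated field of characteristic $p>2$, and set $\Gamma=\Gal(k^{\sep}/k)$. There is a constant $c(k)$ such that, for every K3 surface $X$ over $k$ and every integer $n\geq1$ prime to $p$, the kernel and the cokernel of
\[
\Pic(X)/n\longrightarrow H^2_{\text{\'et}}(X_{k^{\sep}},\mu_n)^{\Gamma}
\]
have order at most $c(k)$.
\end{introthm}

Letting $n$ run through the powers of a prime gives back the Tate conjecture in odd characteristic, a theorem of Madapusi Pera \cite{MP15}. That theorem is one of our inputs. The new point is that one constant serves for all $X$, whatever the degree of the polarization, the Picard rank, or the places of bad reduction. We deduce Theorem~\ref{thm:main} from:

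\begin{introthm}\label{thm:brauer}
With $k$ as above, the prime-to-$p$ parts of the groups
\[
\Br(X_{k^{\sep}})^{\Gamma},\qquad \Br(X)/\operatorname{im}\Br(k),\qquad \Pic(X)^\vee/\Pic(X)
\]
have order bounded in terms of $k$, as $X$ runs over all K3 surfaces over $k$.
\end{introthm}

For number fields, statements of this kind have been conjectured by V\'arilly-Alvarado \cite{VA} and Shafarevich \cite{Sha}. The closest earlier results are these:
\begin{enumerate}
\item The Tate conjecture with $\Q_\ell$-coefficients is proved in \cite{MP15}, after work of Nygaard--Ogus, Maulik and Charles \cite{NO,Mau,Cha}. For characteristic $2$, see \cite{KMP}.
\item With a constant that depends on $X$, Theorems~\ref{thm:main} and~\ref{thm:brauer} are due to Skorobogatov--Zarhin \cite{SZ}. Ito \cite{Ito} treats $p=2$, and Lazda--Skorobogatov \cite{LS} treat $p$-primary torsion. For finite $k$, uniformity follows because there are only finitely many $X$ \cite{LMS,MP15}.
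\item The $\ell$-primary part of the Brauer group, for fixed $\ell$, is uniformly bounded in a fixed one-parameter family \cite{CC,Amb}. Over number fields, there are uniform bounds for K3 surfaces with complex multiplication \cite{OS}.
\item For the Kummer surface of a product of elliptic curves, the question is a form of the Frey--Mazur conjecture. Over function fields this has been studied by Bakker--Tsimerman \cite{BT} in characteristic $0$, and by Sajadi \cite{Saj} for semistable curves in any characteristic.
\end{enumerate}

\subsection*{Curves of bounded genus}
The essential case is geometric.

\begin{introthm}\label{thm:geometric}
Let $k$ be the function field of a curve of genus $g$ over an algebraically closed field of characteristic $p>2$. Then the conclusions of Theorems~\ref{thm:main} and~\ref{thm:brauer} hold for all non-isotrivial K3 surfaces over $k$, with a constant that depends only on $p$ and $g$.
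\end{introthm}

The Kuga--Satake construction turns such a surface into a curve in a fixed Shimura variety. Let $d$ be the degree of the Hodge bundle on this curve, and let $w$ measure the ramification, tame and wild, of the transcendental cohomology. Suppose that there is an invariant Brauer class of large order $n$. After an isogeny, we prove
\[
n^{\epsilon}w\ll d\qquad\text{and}\qquad d\ll g+1+w.
\]
These bound $d$. The curve then moves in a bounded family, and this bounds $n$. The idea of showing that ramification is small compared with degree is taken from \cite{BT}, where it is carried out with hyperbolic geometry. That tool is not available modulo $p$.

\subsection*{Special divisors}
For the first inequality, we sum Kudla's Green function \cite{Kud} over all non-zero vectors of a lattice and of its dual. Poisson summation for the Kudla--Millson form \cite{KM} then expresses the Hodge bundle as a \emph{positive} combination of special and boundary divisors. Such a relation survives reduction modulo $p$. We choose the lattice so that the combination has small multiplicity along the curve and large multiplicity at its points of ramification. The relation itself is an instance of the modularity of special divisors. Much more precise forms of that modularity on toroidal compactifications are in \cite{BZ,EGT}; we give a direct proof of what we need.

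\subsection*{Isogenies}
The second inequality cannot hold without an isogeny, as Frobenius twists show. Bakker--Shankar--Tsimerman \cite{BST} bound Hodge degrees up to $p$-power isogeny over a fixed open curve. We need a bound that is linear in the ramification of the transcendental part, and an isogenous point that is equivariant for wild inertia. We obtain both from elementary modifications of crystals, in the manner of Langton \cite{Lan}.

\subsection*{Further remarks}
The prime $p$ has to be excluded from Theorem~\ref{thm:brauer}. If $E$ is a non-isotrivial elliptic curve, then $p^m$ divides the discriminant of the Picard lattice of the Kummer surface of $E\times E^{(p^m)}$.

We do not treat characteristic $2$ or number fields, and our constants are not explicit. We also do not obtain bounds in terms of the gonality, or for the discriminant of the geometric Picard lattice when $\Gamma$ acts on it non-trivially.

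\subsection*{Notational conventions}
We fix an odd prime $p$ and an algebraically closed field $\kappa$ of infinite transcendence degree over $\F_p$. Curves are smooth, projective and connected over $\kappa$. We write $a\ll b$ if $a\leq cb$ for a positive constant $c$ depending only on these choices, and $a\asymp b$ if $a\ll b\ll a$. We set $\Zh=\prod_{\ell\ne p}\Z_\ell$ and $\mathbb A_f^p=\Zh\otimes\Q$. The index $[L:L']\in\Q_{>0}$ is defined for any two commensurable groups. The \textbf{distance} between two $p$-adic lattices $M,M'$ is the least $a\geq0$ with $p^aM\subset M'\subset p^{-a}M$.

\section{Shimura varieties}\label{sec:shimura}

We rely on \cite{Kis10,MP16} for integral models and on \cite{MP19} for their compactifications.

\subsection{}\label{sh:setup}
Let $\Lambda=U^{\oplus2}\oplus E_8^{\oplus4}$. This is an even unimodular lattice of signature $(34,2)$ and rank $r=36$. Set $G=\SO(\Lambda)$, $\Lambda^p=\Lambda\otimes\Zh$ and $V=\Lambda\otimes\mathbb A_f^p$. Let $K_0$ be the kernel of $G(\Zh)\to G(\Z/4)$, and let $n_0=|G(\Z/4)|$.

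For $K\subset K_0$ open, let $\Ss_K$ be the smooth canonical model over $\Z_{(p)}$ of the Shimura variety for $G$ of level $G(\Z_p)K$. Set $\Ss=\Ss_{K_0}$ and $\Ss_\infty=\varprojlim\Ss_K$. The group $G(\Zh)$ acts on $\Ss_\infty$, which is a $K_0$-torsor over $\Ss$. So the stabilizer of a geometric point has order dividing $n_0$.

As $(\Z/4)^\times=\{\pm1\}$, the scheme $\Ss$ is also the $\GSpin$ Shimura variety of level $4$. It carries the Kuga--Satake abelian scheme $A$, with its $\Z/2$-grading, its right action of the Clifford algebra $C(\Lambda)$, and a polarization of degree prime to $p$. The group $\GSpin(\Lambda)(\Z/4)$ acts on $(\Ss,A)$. The map from $\Ss$ to the Siegel moduli space is finite and unramified.

A point of $\Ss_\infty$ embeds $\Lambda^p$ as a direct summand of $\End H^1(A,\Zh)$. The crystalline counterpart of $\Lambda^p$ is a self-dual direct summand $\bL$ of $\End H^1_{\mathrm{cris}}(A)$. The Frobenius $\varphi$ is an isometry of $\bL[1/p]$, and has elementary divisors $p,1,\dots,1,p^{-1}$ with respect to $\bL$. The Hodge filtration is determined by an isotropic line bundle $\omega$ in the de Rham realization of $\bL$.

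By an \textbf{isogeny} of points we mean a quasi-isogeny of Kuga--Satake varieties that respects the grading, the Clifford action, $V$ and $\bL[1/p]$. It is a \textbf{$p$-isogeny} if it is an isomorphism on prime-to-$p$ Tate modules.

For a geometric point $z$ of characteristic $p$, let $P(z)$ be the positive definite lattice of special endomorphisms of $A_z$, that is, those whose realizations lie in $\Lambda^p$ and $\bL_z$. Then $P(z)\otimes\Zh$ is a direct summand of $\Lambda^p$, and $P(z)\otimes\Z_p$ is a direct summand of $\bL_z^{\varphi=1}$. If $z$ lies over a field-valued point of $\Ss$, the Galois group of the field acts trivially on $P(z)$, since it acts through a finite group and trivially modulo $4$.

A \textbf{lattice in $V$} is a compact open subgroup $L$. We set $\vol(L)=[\Lambda^p:L]$. If $K$ stabilizes $L$ and $z$ is a geometric point of $\Ss_K$, we set
\[
P(z,L)=\{v\in P(z)\otimes\Z_{(p)}:\ v\in L\}.
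\]
We will use the following known results.

\begin{prp}\label{sh:facts}\mbox{}
\begin{enumerate}
\item If $z$ is defined over a finitely generated field of characteristic $p$, then $P(z)\otimes\Q_\ell$ is the space of vectors in $\Lambda\otimes\Q_\ell$ fixed by an open subgroup of the Galois group.
\item Let $u$ be a semisimple self-isogeny of $z\in\Ss(\overline\F_p)$. Then $z$ is isogenous to the reduction of a point in characteristic $0$ to which $u$ lifts.
\item Two geometric points of $\Ss_\infty\otimes\F_p$ are equal if some isogeny between them is an isomorphism and induces the identity on $\Lambda^p$.
\item For $m>0$, the pairs $(z,v)$ with $v\in P(z,L)$ and $(v,v)=m$ are the points of a finite unramified $\Ss_K$-scheme, flat over $\Z_{(p)}$. Each of its formal branches is cut out by one equation. We write $Z(m,L)$ for the resulting effective divisor on $\Ss_K$.
\end{enumerate}
\end{prp}
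\begin{proof}
Assertion (1) is \cite[Theorem 4]{MP15}, whose $\ell$-independence hypothesis holds by \cite[2.3.1]{Kis17}. For (2), put $u$ in a maximal torus of the group of self-isogenies and apply \cite[2.2.3]{Kis17} and its proof. Assertion (3) follows from \cite[1.3.11]{Kis17} by spreading out. For (4), see \cite{MP16} and \cite[\S4.5]{AGHMP}.
\end{proof}

\subsection{}\label{sh:slopes}
Let $z$ be a point over an algebraically closed field $\Omega$ of characteristic $p$. Set $W=W(\Omega)$ and $N=\bL_z[1/p]$. By Mazur's inequality there are two possibilities. Either all slopes of $N$ vanish, and $z$ is \textbf{supersingular}, or
\[
N=N_-\oplus N_0\oplus N_+,
\]
where $N_0$ has slope $0$ and $N_\pm$ has dimension $h$ and slope $\pm1/h$ for some $h\geq1$. Assume the latter.

Call a lattice $M\subset N$ \textbf{split} if $M=M_-\oplus M_0\oplus M_+$ with $\varphi M_0=M_0$ and $\varphi^{\pm1}M_\pm\subset M_\pm$. The possible $M_+$ form one orbit under $\varphi^\Z$, as do the possible $M_-$, and $\varphi^hM_\pm=p^{\pm1}M_\pm$. The possible $M_0$ correspond to the $\Z_p$-lattices in $N_0^{\varphi=1}$. By the Hodge--Newton decomposition \cite[1.6.1]{Kat}, $\bL_z=\bL_-\oplus\bL_0\oplus\bL_+$ is split.

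Choose $v_+\in\bL_+$ lifting a generator of $\omega_z$, and $v_-\in\bL_-$ with $(v_+,v_-)=1$. Let $\mathcal U$ be the unipotent radical of the stabilizer of the line $Wv_-$. By \cite[\S\S1.5, 2.3]{Kis10}, the deformation space of $z$ is the completion $\operatorname{Spf}W[[t_1,\dots,t_{r-2}]]$ of $\mathcal U$ at the identity. Over it $\bL$ is the constant module, $\omega$ is spanned by $v_+$, and the Frobenius for the lift $t_i\mapsto t_i^p$ is $\varphi$ followed by the tautological element of $\mathcal U$.

\begin{lem}\label{sh:mult}
Let $z$ be non-supersingular, let $v\in P(z)$ be non-zero, and let $p^j$ be the largest power of $p$ dividing $v$. The equation for the deformation locus of $v$, reduced modulo $p$, has multiplicity at most $p^{h(j+1)}$ at $z$.
\end{lem}
\begin{proof}
Write $v=p^jv_0$, and choose $v_1\in\bL_0^{\varphi=1}$ with $(v_0,v_1)=1$. Restrict to the one-parameter subgroup of $\mathcal U$ attached to $v_1$. Its element $u_t$ fixes $N_-$ and sends $v_0$ to $v_0+tv_-$. So the unique Frobenius-invariant power series with constant term $v$ is
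\[
p^j\Bigl(v_0+\sum_{i\geq0}t^{p^i}\varphi^i(v_-)\Bigr).
\]
If $v$ deforms over $\Omega[t]/t^m$, this series is its crystalline realization over the divided power envelope of $(t^m)$. Its coefficients in degrees less than $m$ then lie in $\bL_z$. The coefficient with $i=h(j+1)$ does not lie in $\bL_z$. Hence $m\leq p^{h(j+1)}$.
\end{proof}

\begin{lem}\label{sh:isog}
Let $z\in\Ss_\infty(\Omega)$ be non-supersingular, and let $M\subset N$ be a self-dual split lattice.
\begin{enumerate}
\item There is a unique $z_M\in\Ss_\infty(\Omega)$ with a $p$-isogeny to $z$ that induces the identity on $\Lambda^p$ and identifies $\bL_{z_M}$ with $M$.
\item Suppose that $\Omega$ is an algebraic closure of the function field $k'$ of a curve, that $z$ lies over $\Ss(k')$, and that $M$ comes from a crystal in $z^*\bL[1/p]$ over $k'$. Then $z_M$ lies over $\Ss(k')$.
\end{enumerate}
\end{lem}
\begin{proof}
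Since $C(\Lambda)$ is an Azumaya algebra, $H=H^1_{\mathrm{cris}}(A_z)$ is, up to powers of $p$, the only lattice stable under both $\bL_z$ and $C(\Lambda)$. Uniqueness therefore follows from (\ref{sh:facts})(3).

The Frobenius twist of $z$ corresponds to $\varphi\bL_z$. So for existence we may assume that $M_\pm=\bL_\pm$. Self-dual lattices in $N_0^{\varphi=1}$ form one orbit under the special orthogonal group, so $M=\alpha\bL_z$ with $\alpha\in\GSpin(N_0^{\varphi=1})$. Consider the lift of $z$ to $W$ given by the identity of $\mathcal U$. The element $\alpha$ is an automorphism of its filtered isocrystal $H[1/p]$. It is therefore a quasi-isogeny of the lifted $p$-divisible group, and it acts on the rational Tate module through $\GSpin$. It thus defines a $p$-power Hecke translate of the lift. This translate has good reduction, and by the crystalline comparison theorem its reduction is the required point.

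For (2), let $H'$ be the lattice generated by $H$ under the algebra generated by $M$. It comes from a crystal over $k'$. By the first paragraph it is a multiple of $H^1_{\mathrm{cris}}(A_{z_M})$, so it is a Dieudonn\'e crystal. Dieudonn\'e crystals over $k'$ are equivalent to $p$-divisible groups \cite[Main Theorem 1]{dJ}. So $A_{z_M}$, with its polarization and level structure, descends to $k'$. By uniqueness, the image of $z_M$ in $\Ss$ is defined over the perfect closure of $k'$. As $\Ss$ is unramified over the Siegel space, it is defined over $k'$.
\end{proof}

\subsection{}\label{sh:zink}
We recall an observation from \cite{Zin}. Let $F$ be a semilinear bijection, with non-negative slopes, of a $W[1/p]$-space of dimension at most $r$, and let $M$ be a lattice. Then $\sum_{0\le i<r}F^iM$ is $F$-stable. Indeed, $M'=\sum_{i\ge0}F^iM$ is a lattice, and the images of the partial sums in $M'/pM'$ increase strictly until they fill it.

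If $u$ is an isometry of finite order of a quadratic space $V'$, we write $V'^u$ for its fixed space and $V'_u$ for the orthogonal complement of $V'^u$.

\begin{lem}\label{sh:half}
Let $z$ be any geometric point of $\Ss_\infty\otimes\F_p$. Let $u$ be a self-isogeny of $z$ that preserves $\Lambda^p$ and acts on it with order dividing $n_0$. Suppose that $u\bL_z$ is at distance $\ll1$ from $\bL_z$. Then there is a sublattice $Q\subset P(z)$ with $\disc Q\ll1$ that spans either $V^u$ or $V_u$.
\end{lem}
\begin{proof}
Spread out $u$ and the image of $z$ in $\Ss$ over a normal variety over a finite field. At a closed point, apply (\ref{sh:facts})(2). In the rational Hodge structure of the lift, the line of type $(1,-1)$ lies in one of the two summands defined by $u$. The other summand consists of special endomorphisms. It follows that the dimension of each summand is the same in all realizations, and that each Frobenius element acts trivially on one of the two $2$-adic summands.

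By Chebotarev's theorem the $2$-adic monodromy group is the union of the kernels of its actions on the two summands. So it equals one of these kernels. By (\ref{sh:facts})(1), the corresponding summand is spanned by special endomorphisms. Let $Q$ be its intersection with $P(z)$. By dimension, $Q$ spans the corresponding summand in every realization.

The projector onto this summand is integral on $\Lambda^p$ after multiplication by $n_0$. This bounds the prime-to-$p$ part of $\disc Q$. The projector also has bounded denominator on $\bL_z$, so $M=\bL_z\cap(Q\otimes W[1/p])$ has bounded discriminant. By (\ref{sh:zink}), $M$ is at distance at most $r$ from a $\varphi$-fixed lattice. So $M^{\varphi=1}=Q\otimes\Z_p$ has bounded discriminant too.
\end{proof}

\subsection{}\label{sh:toroidal}
We need the following facts from \cite{MP19}. For suitable cone decompositions, $\Ss_K$ has a smooth projective compactification $\Sb_K$ over $\Z_{(p)}$ whose boundary is a relative normal crossings divisor. The maps given by changing $K$ or by subdividing are log \'etale. We fix one compactification $\Sb$ of $\Ss$ to which the action of $G(\Z/4)$ extends, and take all the others to map to it.

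The scheme $A$ extends to a semi-abelian scheme that degenerates along the boundary. The crystals $H^1_{\mathrm{cris}}(A)$ and $\bL$ extend, with their Frobenius structures, to logarithmic crystals with nilpotent residues, and $\omega$ extends as a sub-bundle. A power of $\omega$ comes from an ample bundle on the minimal compactification, which contains $\Ss$ as an open subscheme.

Along each stratum, the formal completion of $\Sb$ is that of a twisted torus embedding of a scheme $Y$, which is a torsor under a split torus $\mathbb E$. These charts are functorial for the Hecke action \cite[\S4.1]{MP19}. In particular, an element of $G(\Z/4)$ that preserves the stratum acts on the completion through compatible automorphisms of $Y$ and $\mathbb E$. For the open stratum we take $Y=\Ss$ and $\mathbb E=1$.

Let $x,z$ be points of $\Ss_K$ over $\kappa((t))$, or over a finite extension, and let $j>0$. We write $x\equiv z\pmod{t^j}$ if their extensions to $\Sb_K$ agree modulo $t^j$ as logarithmic maps. Thus they have the same specialization, and near it
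\[
f(x)\equiv f(z),\qquad f'(x)/f'(z)\equiv1\pmod{t^j}
\]
for regular functions $f$ and for functions $f'$ invertible off the boundary. This relation does not depend on the cone decomposition. By log \'etaleness, if $x\equiv z\pmod{t^j}$ and $x'$ lifts $x$ to a higher level, then exactly one lift $z'$ of $z$ is congruent to $x'$ modulo some positive power of $t$. It satisfies $x'\equiv z'\pmod{t^j}$, and it is defined over any field over which $x'$ and $z$ are.

\begin{lem}\label{sh:fixed}
Let $\alpha\in G(\Z/4)$ and $x\in\Ss(\kappa((t)))$, and suppose that $x\alpha\equiv x\pmod{t^j}$ for an integer $j\geq1$. Then there is $z\in\Ss(\kappa((t)))$ with $z\alpha=z$ and $z\equiv x\pmod{t^{j'}}$, where $j'\gg j$ is a positive integer.
\end{lem}
\begin{proof}
The element $\alpha$ fixes the specialization of $x$, so we can work in the chart $Y$ of the stratum containing it. There is a unique cocharacter $\mu$ of $\mathbb E$ such that $x_0=\mu(t)^{-1}x$ lies in $Y(\kappa[[t]])$. The hypothesis shows that $\alpha$ fixes $\mu$, and that $x_0$ modulo $t^j$ is a point of the fixed scheme $Y^\alpha$.

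By Greenberg's theorem \cite{Gre}, there is a constant $c$, depending on $Y^\alpha\subset Y$, such that for $j\geq c$ the point $x_0$ is congruent modulo $t^{\lceil j/c\rceil}$ to some $z_0\in Y^\alpha(\kappa[[t]])$. For $j<c$, let $z_0$ be the constant point through the specialization of $x_0$. In both cases take $z=\mu(t)z_0$. Only finitely many pairs $(Y,\alpha)$ occur.
\end{proof}

\section{An inequality from special divisors}\label{sec:theta}

Fix a lattice $L\subset V$, an open subgroup $K\subset K_0$ stabilizing it, and a real number $y>0$. Set
\[
\lambda=y^{-r/2}\vol(L)^{-1}.
\]
Write $\overline Z(m,L)$ for the closure of $Z(m,L)$ in $\Sb_K$.

On each complex component we identify the Betti lattice with $\Lambda$, and write $L$ also for the $\Z$-lattice that agrees with $\Lambda$ at $p$ and with $L$ elsewhere. Let $B$ be a component of the complex boundary, and let $\mathfrak n\neq0$ be the logarithm of the monodromy around it. If $\mathfrak n^a$ is its last non-zero power, then
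\[
\mathfrak n^a\Lambda=\nu_BI_B,
\]
with $\nu_B$ a positive integer and $I_B$ a primitive isotropic sublattice. Either $a=2$ and $\rk I_B=1$, or $a=1$ and $\rk I_B=2$.

\begin{prp}\label{th:relation}
In $H^2(\Sb_K(\C),\R)$ there is a convergent expansion
\[
(1+\lambda)c_1(\omega)=\sum_{m>0}e^{-\pi ym}[\overline Z(m,L)]+\lambda\sum_{m>0}e^{-\pi m/y}[\overline Z(m,L^\vee)]+\sum_Ba_B[B],
\]
in which $a_B\gg(\nu_B/y)^{\rk I_B/2}\,[I_B:I_B\cap L]^{-1}$.
\end{prp}
\begin{proof}
We work on the period domain. Let $w$ be a local generator of $\omega$, and set $\|w\|^2=-(w,\overline w)$. For $v\in\Lambda\otimes\R$ set $R(v)=2|(v,w)|^2/\|w\|^2$. Then $|v|^2=(v,v)+2R(v)$ is positive definite. For $v\neq0$, Kudla's function is
\[
\xi(v)=e^{-\pi(v,v)}E_1(2\pi R(v))\geq0,\qquad E_1(u)=\int_u^\infty e^{-s}\frac{ds}{s}.
\]
Normalize $dd^c$ so that $dd^c\log|f|^2$ is the divisor of $f$, and set $\Theta=-dd^c\log\|w\|^2$. Let $\delta_v$ be the current of integration along the divisor $(v,w)=0$, which is empty unless $(v,v)>0$. Since $E_1(u)+\log u$ is smooth,
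\[
dd^c\xi(v)=\phi(v)-e^{-\pi(v,v)}\delta_v
\]
for a smooth form $\phi(v)$. To compute it, move along $w+t\eta+O(t^2)$, where $\|w\|=1$, $\eta$ is orthogonal to $w$ and $\overline w$, and $(\eta,\overline\eta)=1$. At $t=0$ we have $\partial_t\log R=(v,\eta)/(v,w)$ and $\partial_t\partial_{\overline t}\log R=1$. In this direction we get
\[
\phi(v)/\Theta=\bigl(4\pi|(v,\eta)|^2-1\bigr)e^{-\pi|v|^2}.
\]
As a function of $v$, this is a Hermite function of degree $2$. Its Fourier transform is its negative, and its value at $0$ is $-1$.

The lattice $y^{1/2}L$ has covolume $\lambda^{-1}$. Set
\[
\Xi=\sum_{0\neq v\in L}\xi(y^{1/2}v)+\lambda\sum_{0\ne v\in L^\vee}\xi(y^{-1/2}v),\qquad
\psi=-\Xi-(1+\lambda)\log\|w\|^2.
\]
The sums converge locally in $L^1$. Indeed, $E_1(u)\leq e^{-u}\log(1+1/u)$, and the functions $\log R(v)$, for $v$ in a fixed sphere, are locally bounded in $L^1$. Poisson summation now gives
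\[
dd^c\psi=\sum_{v\in L\smallsetminus0}e^{-\pi y(v,v)}\delta_v+\lambda\sum_{v\in L^\vee\smallsetminus0}e^{-\pi(v,v)/y}\delta_v.
\]
In particular, $\psi$ is plurisubharmonic. The function $\Xi$ descends to $\Ss_K(\C)$.

Near a point of $B$ lying on no other component, let $\zeta=e^{2\pi i\tau}$ be an equation for $B$, and set $s=\operatorname{Im}\tau$. By the nilpotent orbit theorem \cite{Sch}, the extension of $\omega$ has a generator $w=\exp(\tau\mathfrak n)w_0$ with $w_0$ holomorphic across $B$. Then $\|w\|^2=-(\exp(2is\mathfrak n)w_0,\overline w_0)$, and $(v,w)=(v,w_0)$ for $v\in I_B$. Write $\nu=\nu_B$ and $J=[I_B:I_B\cap L]$. We count the $v\in I_B\cap L$ with $2\pi yR(v)\leq1$ as $s\to\infty$.

If $I_B=\Z v_1$, then $\mathfrak n^2v=\pm\nu(v,v_1)v_1$. The limit mixed Hodge structure shows that $(v_1,w_0)\neq0$ on $B$, and $\|w\|^2\sim2s^2\nu|(v_1,w_0)|^2$. So the count is asymptotic to $s(2\nu/\pi y)^{1/2}/J$.

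If $I_B=\Z v_1\oplus\Z v_2$, then $\mathfrak nv=\pm\nu((v,v_1)v_2-(v,v_2)v_1)$. The limit mixed Hodge structure shows that $v\mapsto(v,w_0)$ embeds $I_B$ as a lattice in $\C$, say of covolume $c$. Then $\|w\|^2\sim4s\nu c$. So the count is asymptotic to $s\nu/(yJ)$.

Each non-zero vector counted contributes at least $E_1(1)$ to $\Xi$, and $\|w\|\to\infty$. As $\log|\zeta|^2=-4\pi s$, we obtain $\psi\leq a\log|\zeta|^2+O(1)$ locally uniformly, with $a\gg(\nu/y)^{\rk I_B/2}/J$.

Thus $\psi$ extends as a plurisubharmonic function across the smooth part of the boundary, and then across the rest, which has codimension $2$. We obtain a closed positive current in the class $(1+\lambda)c_1(\omega)$. Its restriction to $\Ss_K(\C)$ is the sum of divisors found above. By the support theorem, the remaining part is $\sum a_B[B]$, where $a_B$ is the generic Lelong number along $B$. Our estimate gives $a_B\geq a$.
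\end{proof}

\subsection{}\label{th:defs}
For a geometric point $z$ of $\Ss_K\otimes\F_p$, set
\[
\theta(z)=\sum_{0\neq v\in P(z,L)}e^{-\pi y(v,v)}+\lambda\sum_{0\ne v\in P(z,L^\vee)}e^{-\pi(v,v)/y}.
\]
If $z$ is not supersingular, define $\theta^\sharp(z)$ in the same way, but with the term for $v$ multiplied by $p^{h(j+1)}$. Here $p^j$ is the largest power of $p$ dividing $v$ in $P(z)\otimes\Z_{(p)}$.

Let $C'$ be a curve with function field $k'$, and let $x\in\Ss_K(k')$. A \textbf{cusp} is a point $s\in C'$ that $x$ maps to the boundary. After subdividing, we may assume that each cusp maps to a smooth point of the boundary. Suppose that $C'$ meets the boundary there with multiplicity $\mu_s$. By Abhyankar's lemma, the local monodromy at $s$ is generated by $\gamma=\exp(\mu_s\mathfrak n)$, where $\mathfrak n$ belongs to the corresponding complex component $B$. If $(\gamma-1)^a$ is the last non-zero power of $\gamma-1$, then
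\[
(\gamma-1)^a\Lambda^p=\nu_sI_s.
\]
Here $I_s=I_B\otimes\Zh$, and $\nu_s$ is the prime-to-$p$ part of $\mu_s^a\nu_B$. Set
\[
\beta_s=(\nu_s/y)^{\rk I_s/2}\,[I_s:I_s\cap L]^{-1}.
\]
Since $a\rk I_s=2$, we have $\mu_sa_B\gg\beta_s$.

\begin{thm}\label{th:ineq}
There is a constant $0<c\ll1$ with the following property. Let $x\in\Ss_K(k')$ be non-supersingular. For $s$ in a finite set $\Sigma\subset C'$, let $z_s$ be a point of $\Ss_K$ over the completion $k'_s=\kappa((t))$ with $z_s\equiv x\pmod{t^{j_s}}$. Then
\[
c^{-1}\sum_{s\text{ a cusp}}\beta_s+\sum_{s\in\Sigma}j_s\bigl(\theta(z_s)-\theta^\sharp(x)\bigr)\leq\bigl(1+\lambda+c\,\theta^\sharp(x)\bigr)\deg x^*\omega.
\]
\end{thm}
\begin{proof}
Push the logarithmic tangent bundle of $\Sb_\kappa$ forward to the minimal compactification. After twisting by a power $\omega^a$ it is globally generated. Dually, there is a map from $\Omega^1_{\Sb_\kappa}(\log)$ to a sum of copies of $\omega^a$ that is injective on all fibers over $\Ss_\kappa$. By log \'etaleness, the same holds on $\Sb_K$, with the same $a$.

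Let $Z$ be an effective divisor on $\Sb_{K,\kappa}$. Let $m_x$ and $m_s$ be its multiplicities at the field-valued points $x$ and $z_s$. The leading Taylor term of its equation is a non-zero section of $x^*(\mathscr O(Z)\otimes\Sym^{m_x}\Omega^1)$ over $C'$. In local coordinates, the components of this section are the divided derivatives of order $m_x$ of the equation, evaluated at $x$. Expanding the equation around $z_s$ shows that they vanish at $s$ to order at least $j_s(m_s-m_x)$. Mapping to a sum of copies of $\mathscr O(Z)\otimes\omega^{am_x}$, we find
\begin{equation}\label{th:jets}
\deg x^*\mathscr O(Z)\geq\sum_{s\in\Sigma}j_s(m_s-m_x)-am_x\deg x^*\omega.
\end{equation}

Since $\Sb_K$ is smooth and proper, the degree on $C'$ of a line bundle on $\Sb_K$ depends only on its Chern class in characteristic $0$. So we may evaluate (\ref{th:relation}) on $C'$. The boundary contributes $\sum\mu_sa_B$. To each special divisor apply \eqref{th:jets}. By (\ref{sh:facts})(4), its branches at a point correspond to the special endomorphisms of the given norm. So the weighted sum of the $m_s$ is at least $\theta(z_s)$. By (\ref{sh:mult}), the weighted sum of the $m_x$ is at most $\theta^\sharp(x)$.
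\end{proof}

\section{An Arakelov inequality up to isogeny}\label{sec:arakelov}

\subsection{}\label{ar:lattices}
Let $C$ be a curve and $S\subset C$ a finite set. Set $\chi=\max(1,2g(C)-2+|S|)$. Let $\mathcal V$ be a logarithmic $F$-isocrystal on $(C,S)$ of rank at most $r$, with a non-degenerate symmetric pairing preserved by $\varphi$. A \textbf{lattice} in $\mathcal V$ is a locally free logarithmic crystal $M$ with $M[1/p]=\mathcal V$.

Lift $(C,S)$ to $W(\kappa)$. Lattices are then the vector bundles on the lift that extend $\mathcal V$ and are stable under the connection. Reflexive sheaves on a regular surface are locally free. So lattices correspond to connection-stable lattices over the Cohen ring of $\kappa(C)$, and we use this to define their intersections and sums. Let $F$ be the absolute Frobenius, and write $\varphi M$ for the image of $F^*M$ under $\varphi$.

By the pairing, $M/pM$ has degree $0$. For a coherent sheaf $\mathcal E$ on the lift that is killed by a power of $p$, define $\deg\mathcal E$ additively from the degree of sheaves on $C$. For lattices $M,M'$ set
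\[
\delta(M,M')=\deg(M/M'')-\deg(M'/M''),
\]
where $M''$ is any lattice contained in both. Define
\[
\hgt(M)=\delta(M,\varphi M)/(p-1).
\]

\begin{lem}\label{ar:height}\mbox{}
\begin{enumerate}
\item $\hgt(M')-\hgt(M)=\delta(M,M')$. In particular, the preimage in $M$ of a horizontal sub-bundle $\mathcal P\subset M/pM$ has height $\hgt(M)-\deg\mathcal P$.
\item $\hgt(pM)=\hgt(M^\vee)=\hgt(M)$ and $\hgt(\varphi M)=p\hgt(M)$. Pull-back along a finite map of curves multiplies heights by its degree.
\item $\hgt(M\cap M')+\hgt(M+M')\leq\hgt(M)+\hgt(M')$.
\item $\hgt(M)\geq0$, and every sub-bundle of $M/pM$ has degree at most $\hgt(M)$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $pM\subset M'\subset M$. Then $M/M'$ is a vector bundle on $C$, and its formation commutes with pull-back. Moreover $\varphi M/\varphi M'=F^*(M/M')$ and $M'^\vee/M^\vee=(M/M')^\vee$. Any two lattices are joined by a chain of such inclusions. So $\delta$ is multiplied by $p$ under $\varphi$ and is preserved by duality. This gives (1) and (2).

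The map $M/(M\cap M')\to(M+M')/M'$ is injective with cokernel of finite length, which gives (3).

For (4), let $a$ be the distance from $M$ to $\varphi M$, and let $d$ be the largest degree of a subsheaf of $M/pM$. Then $p^{ai}\varphi^iM/p^{2ai}M$ has a filtration whose $2ai$ graded pieces are subsheaves of $M/pM$. Hence
\[
(p^i-1)\hgt(M)=\delta(M,\varphi^iM)\geq-2aid
\]
for all $i\geq1$, and $\hgt(M)\geq0$. If $\mathcal P\subset M/pM$ is any sub-bundle, then $F^*\mathcal P$ is horizontal in $\varphi M/p\varphi M$. Its preimage has height $p\hgt(M)-p\deg\mathcal P$, which must be non-negative.
\end{proof}

Call a lattice \textbf{almost self-dual} if $pM^\vee\subset M\subset M^\vee$. If $M\subset M^\vee$ and $M$ is not almost self-dual, then $M+(p^{-1}M\cap pM^\vee)$ is strictly larger and is still contained in its dual. So any lattice contained in its dual can be enlarged to an almost self-dual one using only sums, intersections, duals and scalings.

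\begin{prp}\label{ar:minimal}
Suppose that $\mathcal V$ contains a lattice $M$ with $pM\subset\varphi M\subset p^{-1}M$. Then it contains one that is moreover almost self-dual and has $\hgt(M)\ll\chi$. If a finite group acts on $(C,S,\mathcal V)$, we can take $M$ to be invariant.
\end{prp}
\begin{proof}
The class of lattices with $pM\subset\varphi M\subset p^{-1}M$ is closed under sums, intersections, duals and scalings. By (\ref{ar:height}), the height attains a minimum on it, and the minimizers are closed under the same operations. So there is an invariant almost self-dual minimizer $M$. Set $\mathcal E=M/pM$.

For any bundle $\mathcal E'$ of rank at most $r$, the Harder--Narasimhan slopes satisfy \cite{Sun}
\[
p\mu_{\min}(\mathcal E')-r\chi\leq\mu_{\min}(F^*\mathcal E'),\qquad\mu_{\max}(F^*\mathcal E')\leq p\mu_{\max}(\mathcal E')+r\chi.
\]
Let $\mu_1>\mu_2>\cdots$ be the slopes of $\mathcal E$. Suppose that $\mu_i>p\max(\mu_{i+1},0)+r\chi$, and let $\mathcal P\subset\mathcal E$ be the part with slopes at least $\mu_i$. The connection, $p\varphi$ and $p\varphi^{-1}$ induce maps
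\[
\mathcal P\to(\mathcal E/\mathcal P)\otimes\Omega^1_C(S),\qquad F^*\mathcal P\to\mathcal E/\mathcal P,\qquad\mathcal P\to F^*(\mathcal E/\mathcal P).
\]
All three vanish, by comparison of slopes. So the preimage of $\mathcal P$ is a lattice in our class, and its height is $\hgt(M)-\deg\mathcal P<\hgt(M)$. This is impossible.

Thus $\mu_i\leq p\max(\mu_{i+1},0)+r\chi$ for all $i$. The last slope is at most $0$, so $\mu_1\ll\chi$. Finally, $(p-1)\hgt(M)=\deg(pM/p^2\varphi M)$. This sheaf is an extension of two subsheaves of $F^*\mathcal E$, so its degree is $\ll\chi$.
\end{proof}

\subsection{}\label{ar:point}
Now let $C$ be a curve of genus $g$, with function field $k$ and Galois group $\Gamma=\Aut(\overline k/k)$. Consider a $k$-point of the stack $[\Ss_\infty/G(\Zh)]$. It is given by $x\in\Ss_\infty(k^{\sep})$ and a continuous homomorphism $\rho:\Gamma\to G(\Zh)$ with $\sigma(x)=x\rho(\sigma)$. Assume that $x$ is not supersingular. Set
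\[
P=P(x),\qquad T=P^\perp\subset\Lambda^p,\qquad b=\rk T\geq2.
\]
Let $k_1\subset k_2$ be the Galois extensions of $k$ cut out by $T/4T$ and by $\Lambda^p/4\Lambda^p$, and let $C_1,C_2$ be the corresponding curves. Then $x$ lies over $\Ss(k_2)$. Let $S_2\subset C_2$ be its set of cusps, and let $S_1\subset C_1$ be the image of $S_2$. From now on,
\[
\chi=\max(1,2g(C_1)-2+|S_1|).
\]
It is important to use $C_1$ here, since we will have no control of the ramification of $P$.

By \cite{Ked04} and \cite[6.4.5]{Ked07}, logarithmic $F$-isocrystals with nilpotent residues on a curve restrict fully faithfully to $F$-isocrystals on a dense open subset. An overconvergent $F$-isocrystal has such an extension if its local monodromy is unipotent. In particular, on $(C_2,S_2)$ the isocrystal $\mathcal V=x^*\bL[1/p]$ is the orthogonal sum of the constant isocrystal spanned by $P$ and a complement $\mathcal T$. Both summands are $\Gal(k_2/k)$-equivariant.

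\begin{lem}\label{ar:descent}
$\mathcal T$ descends to a logarithmic $F$-isocrystal on $(C_1,S_1)$.
\end{lem}
\begin{proof}
It descends, as an overconvergent $F$-isocrystal, to a dense open subset of $C_1$. It suffices to show that, for $s\in C_2$, every $\gamma\in\Gal(k_2/k_1)$ fixing $s$ acts trivially on the fiber $\mathcal T_s$. The local monodromy on $C_1$ is then unipotent, and trivial outside $S_1$.

Using the action of $\GSpin(\Lambda)(\Z/4)$, lift $\gamma$ to a semilinear automorphism $\widetilde\gamma$ of $A_x$ of finite order. On $T\otimes\Z_2$ the inertia group of $k_1$ acts quasi-unipotently and trivially modulo $4$, hence unipotently. So $\gamma$ has determinant $1$ on $P$, and it acts there as some $\alpha\in\GSpin(P_\Q)\subset\End(A_x)_\Q^\times$. The element $\alpha$ commutes with $\widetilde\gamma$ and with $\mathcal T$, and a power of $\vartheta=\alpha^{-1}\widetilde\gamma$ is a scalar.

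Combined with a lift of $\gamma$ to the inertia group, $\vartheta$ acts on $H^1(A_x,\Q_2)$ by an element of $\GSpin$ that is unipotent on $\Lambda\otimes\Q_2$. This element is a scalar $a$ times a unipotent. So $\vartheta$ acts on the semi-abelian fiber at $s$ as multiplication by $a\in\Q$, and it scales the polarization by $a^2$. The weight-graded pieces of the fiber at $s$ of $H^1_{\mathrm{cris}}(A_x)[1/p]$ are given by the toric and abelian parts of that fiber and, through the polarization, by the dual of the toric part \cite[\S1]{MP19}. Hence $\vartheta$ acts as $a$ on each of them. Being semisimple, it acts as $a$ on the whole fiber. So it acts trivially on $\mathcal V_s$, and $\gamma$ acts trivially on $\mathcal T_s$.
\end{proof}

The group $\Gamma$ acts semilinearly on the $W(\overline k)$-isocrystal $N=\bL_x[1/p]$. By the uniqueness in (\ref{sh:isog}), for a self-dual split lattice $M\subset N$ we have
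\begin{equation}\label{ar:equivariance}
\sigma(x_M)=x_{\sigma M}\,\rho(\sigma).
\end{equation}

\begin{thm}\label{ar:main}
There are a Galois extension $k'/k$ containing $k_2$, of degree $\ll1$, and a $\Gamma$-stable set $\mathcal M$ of self-dual split lattices in $N$, each fixed by $\Aut(\overline k/k')$, such that:
\begin{enumerate}
\item the cardinality of $\mathcal M$ is $\ll1$ and prime to $p$;
\item the members of $\mathcal M$ are at distance $\ll1$ from each other;
\item for $M\in\mathcal M$, the point $x_M$ lies over $\Ss(k')$, and $\deg x_M^*\omega\ll\chi$ on the curve $C'$ attached to $k'$.
\end{enumerate}
\end{thm}
\begin{proof}
Apply (\ref{ar:minimal}) to $\mathcal T$ on $(C_1,S_1)$, with the group $\Gal(k_1/k)$. Its hypothesis is satisfied by the lattice that is generically $\mathcal T\cap x^*\bL$. Pull the result back to $C_2$, and add an invariant almost self-dual lattice in $P\otimes\Q_p$. We get an invariant almost self-dual lattice $M^\circ$ in $\mathcal V$, at distance at most $1$ from $\varphi M^\circ$, with $\hgt(M^\circ)\ll\chi$. We identify lattices in $\mathcal V$, over $C_2$ or a separable cover, with the lattices they define in $N$.

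\emph{Step 1: split lattices near $M^\circ$.} Apply (\ref{sh:zink}) to $M^\circ$ and $p\varphi^h$. The Fitting decomposition splits the resulting lattice into a part in $N_-$ and a part in $N_0\oplus N_+$. Apply (\ref{sh:zink}) to the first part with $\varphi^{-1}$ and to the second with $\varphi$, and use the Fitting decomposition again. This produces a $\Gamma$-stable split lattice $M^1$ at distance $\ll1$ from $M^\circ$, and hence from its own dual.

Scale $(M^1_0)^{\varphi=1}$ by a bounded power of $p$ and enlarge it to a $\Gamma$-stable almost self-dual $\Z_p$-lattice $\Delta$. The space $N_0^{\varphi=1}$ contains a self-dual lattice, so all its maximal integral lattices are self-dual. Therefore $\Delta^\vee/\Delta$ is a split quadratic space over $\F_p$, say of dimension $2m$. The self-dual lattices $\Delta'\supset\Delta$ correspond to its Lagrangians. There are $\prod_{i=0}^{m-1}(p^i+1)$ of these, a number prime to $p$. Let $\mathcal M^1$ be the set of lattices
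\[
M^1_-\oplus(\Delta'\otimes W(\overline k))\oplus(M^1_-)^\vee.
\]
They are self-dual and split, and lie within a distance $c_1\ll1$ of $M^\circ$. Set $\Psi=\varphi^h$, $a=c_1+2$ and $\mathcal M=\Psi^{2a}\mathcal M^1$. Let $k'$ be the extension of $k_2$ cut out by the action on $\mathcal M$. Then (1) and (2) hold.

\emph{Step 2: separating the slopes.} Let $M\in\mathcal M$. The lattice $\Psi^iM^\circ$ is within distance $c_1$ of $p^{2a-i}M_-\oplus M_0\oplus p^{i-2a}M_+$. Consider
\[
R_-=p^a\Psi^{4a}M^\circ,\qquad R_0=p^{-a}(M^\circ\cap\Psi^{4a}M^\circ),\qquad R_+=p^aM^\circ.
\]
These are lattices on $C'$ of height $\ll\chi$. For each index $*\in\{-,0,+\}$ we have $p^{-2}M_*\subset R_*\subset N_*+p^2M$. It follows that, for $|i|\leq2$ and any integer $m$,
\begin{equation}\label{ar:formula}
\Psi^iM=(p^{m-i}\Psi^mM\cap R_-)+(\Psi^mM\cap R_0)+(p^{i-m}\Psi^mM\cap R_+).
\end{equation}

\emph{Step 3: descent and degree.} By Galois descent, $M$ is defined over the Witt vectors of the perfect closure of $k'$. It is determined by a submodule of a module of finite length, so some $\Psi^mM$ is defined over the Cohen ring of $k'$. The derivative of a Frobenius lift is divisible by $p$. So after increasing $m$ this lattice is stable under the connection, and is a lattice on $C'$. By \eqref{ar:formula} with $i=0$, so is $M$.

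Now take $i=2$ and $m=0$. By (\ref{ar:height}),
\[
p^{2h}\hgt(M)\leq3\hgt(M)+\hgt(R_-)+\hgt(R_0)+\hgt(R_+).
\]
Thus $\hgt(M)\ll\chi$. By (\ref{sh:isog})(2), $x_M$ lies over $\Ss(k')$. By full faithfulness, the isogeny identifies $x_M^*\bL$ with the lattice $M$ on $C'$. So $x_M^*\omega$ is a sub-bundle of $M/pM$, and (\ref{ar:height})(4) completes the proof.
\end{proof}

\section{Uniform bounds for the transcendental lattice}\label{sec:bounds}

\begin{lem}\label{bd:finite}
Fix $d$. Let $C'$ run over all curves, and let $x$ run over the non-constant points of $\Ss(\kappa(C'))$ with $\deg x^*\omega\leq d$. The monodromy groups of these points fall into finitely many conjugacy classes of subgroups of $K_0$.
\end{lem}
\begin{proof}
The image of $x$ in the minimal compactification has bounded degree, and $C'$ has bounded degree over this image. Integral curves of bounded degree form a bounded family. By Noetherian induction, their normalizations are fibers of finitely many smooth proper families over smooth connected bases, in which the preimage of the boundary is supported on a relative \'etale divisor.

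The torsor $\Ss_\infty$ is tamely ramified along the boundary. By the specialization theorem for tame fundamental groups \cite[XIII]{SGA1}, its monodromy group on the fibers of each family is constant up to conjugacy. This group is topologically finitely generated, so it has finitely many open subgroups of bounded index.
\end{proof}

\begin{thm}\label{bd:main}
In the situation of (\ref{ar:point}), suppose that no open subgroup of $\Gamma$ fixes a non-zero vector of $T$. Then the orders of $\Hom(T,\Q/\Z)^\Gamma$ and $(T^\vee/T)^\Gamma$ are bounded in terms of $p$ and $g$.
\end{thm}

Homomorphisms are understood to be continuous. The proof occupies the rest of this section. It is enough to bound the order $n$ of an element of either group, and we may assume that $n>n_0$. Such an element gives a $\Gamma$-stable lattice $T_1$, with $T_1\subset T$ or $T\subset T_1\subset T^\vee$. In both cases the quotient of the larger of $T,T_1$ by the smaller is $\Z/n$ with trivial action. Choose $q\in\Z_{(p)}^\times$ with
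\[
[T:T_1]^{1/b}\leq q\leq2[T:T_1]^{1/b}.
\]
Let $k'$, $C'$ and $\mathcal M$ be as in (\ref{ar:main}), and set $\epsilon=1/(r(2r+1))$.

\subsection{}\label{bd:lattices}
We first choose two pairs $(L_i,y_i)$ to which to apply (\ref{th:ineq}). Let $P_*$ be the intersection of the lattices $P(x_M)\subset P[1/p]$, for $M\in\mathcal M$. It is $\Gamma$-stable, and has index $\ll1$ in each $P(x_M)$. The prime-to-$p$ part of $\disc P_*$ is $D=|T^\vee/T|$. Set
\[
y_0=(\disc P_*)^{-1/b}\leq1,\qquad y_1=y_0/q^2.
\]

Up to conjugacy, there are finitely many finite subgroups of $\mathrm{GL}_m(\Z)$ with $m\leq r$. So $P_*$ has a $\Gamma$-invariant positive definite form $(\ ,\ )_0$ whose Gram matrix, in some basis, belongs to a fixed finite list. There is a $\Gamma$-equivariant automorphism $\alpha$ of $P_*\otimes\R$ with $(\alpha v,\alpha v)=y_0(v,v)_0$. The units of $\End_\Gamma(P_*)\otimes\Z_{(p)}$ are dense in $\End_\Gamma(P_*)\otimes\R$. Approximating $\alpha$ by such a unit, we obtain a $\Gamma$-stable lattice $P^\flat$ that agrees with $P_*$ at $p$, and on which $y_0^{-1}(\ ,\ )$ has a Gram matrix with all eigenvalues $\asymp1$.

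Let $P_0$ be the dual of $P^\flat\otimes\Zh$, and set
\[
L_0=T\oplus P_0,\qquad L_1=T_1\oplus qP_0.
\]
These lattices are $\Gamma$-stable. If $K$ is their common stabilizer in $K_0$, each $x_M$ gives a point of $\Ss_K(k')$. Write $\lambda_i,\theta_i,\theta_i^\sharp,\beta_{s,i}$ for the quantities of Section~\ref{sec:theta} attached to $(L_i,y_i)$. We claim that
\begin{equation}\label{bd:small}
\lambda_i\asymp1,\qquad\theta_i^\sharp(x_M)\ll1.
\end{equation}
Indeed, $\vol(L_0)^2=\disc P_*/\disc P^\flat\asymp y_0^{-r}$, and $\vol(L_1)=[T:T_1]q^{r-b}\vol(L_0)\asymp q^r\vol(L_0)$. This gives the first assertion.

For the second, up to a bounded power of $p$, the lattice $P(x_M,L_i)$ lies in $q^i(P^\flat)^\vee$ and $P(x_M,L_i^\vee)$ lies in $q^{-i}P^\flat$. So their non-zero vectors have length $\gg1$ for the forms $y_i(\ ,\ )$ and $y_i^{-1}(\ ,\ )$, respectively. A vector divisible by $p^j$ then has length $\gg p^j$. The weights in $\theta_i^\sharp$ therefore grow at most polynomially with the length, and the Gaussian sums are $\ll1$.

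\begin{lem}\label{bd:cusp}
At every cusp $s\in C'$ we have $\max(\beta_{s,0},\beta_{s,1})\geq n^\epsilon$.
\end{lem}
\begin{proof}
The local monodromy $\gamma$ fixes $P$, so $I_s\subset T$. Hence $\beta_{s,0}\geq(\nu_s/y_0)^{1/2}$, and $\beta_{s,0}^{2b}\geq D\nu_s$. If $T\subset T_1$, then $D\geq n$ and we are done.

Suppose that $T_1\subset T$. We have $D\Lambda^p\subset T\oplus(P\otimes\Zh)$ and $(\gamma-1)T\subset T_1$. So $D\nu_sI_s\subset T_1$. The group $I_s/(I_s\cap T_1)$ is cyclic, so its order is at most $D\nu_s$. Thus $\beta_{s,1}\geq q/(D\nu_s)$, and $\beta_{s,1}\beta_{s,0}^{2b}\geq q\geq n^{1/b}$.
\end{proof}

\begin{lem}\label{bd:elliptic}
Let $z$ and $u$ be as in (\ref{sh:half}). Suppose that $u$ acts on $\Lambda^p$ as $\rho(\sigma)$, for some $\sigma\in\Gamma$ that is non-trivial on $k_1$. Then $1+\max(\theta_0(z),\theta_1(z))\gg n^\epsilon$.
\end{lem}
\begin{proof}
Let $Q\subset P(z)$ be given by (\ref{sh:half}), and let $V^+$ be its span. Let $Q_i$ and $Q_i^*$ be the lattices of vectors in $Q\otimes\Z_{(p)}$ that lie in $L_i$ and in $L_i^\vee$, respectively. Let $\delta_i$ be the covolume of $Q_i$ for $y_i(\ ,\ )$.

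Since $L_i$ is $u$-stable, $L_i^\vee\cap V^+$ has index $\ll1$ in the dual of $L_i\cap V^+$. Also $\disc Q\ll1$. So the covolume of $Q_i^*$ for $y_i^{-1}(\ ,\ )$ is $\ll\delta_i^{-1}$. By Poisson summation, the sum of $e^{-\pi|v|^2}$ over a Euclidean lattice is at least the inverse of its covolume. With \eqref{bd:small}, this gives
\[
1+\theta_i(z)\gg\max(\delta_i,\delta_i^{-1}).
\]

Let $b^+$ be the rank of $T\cap V^+$. It is the same at all primes $\ell\neq p$, since $u$ acts on the $\Z$-lattice $P$. We have $T\cap V_u\neq0$ because $\sigma$ is non-trivial on $k_1$. We have $T\cap V^u\neq0$ because otherwise $\sum_{j=1}^{n_0}u^j$ would kill $T$, and $n_0$ would kill $\Z/n$. So $0<b^+<b$. The definitions give
\[
\delta_1/\delta_0=q^{-b^+}[T\cap V^+:T_1\cap V^+].
\]
Since $u$ acts trivially on $\Z/n$, the operator $\sum_j u^j$ shows that this index is $\asymp1$ if $V^+=V_u$, and is $\asymp[T:T_1]\asymp q^b$ if $V^+=V^u$. In either case $\delta_1/\delta_0\asymp q^m$ for a non-zero integer $m$. So one of $\delta_0^{\pm1},\delta_1^{\pm1}$ is $\gg n^{1/(2b)}$.
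\end{proof}

\begin{proof}[Proof of (\ref{bd:main})]
Let $s\in C'$, with uniformizer $t$. For $\gamma\in\Gal(k'/k)$ set $i_s(\gamma)=\operatorname{ord}_s(\gamma t-t)$ if $\gamma$ fixes $s$, and $i_s(\gamma)=0$ otherwise. Let $w_s$ be the largest value of $i_s(\gamma)$ for $\gamma$ non-trivial on $k_1$, or $0$ if there is no such $\gamma$. If $s$ is a cusp, replace $w_s$ by $\max(w_s,1)$. The Hurwitz formula and the behavior of $i_s$ in quotients \cite[IV, \S1]{Ser} give
\begin{equation}\label{bd:hurwitz}
\chi\ll g+1+\sum_sw_s.
\end{equation}

We may assume that $n$ exceeds any given constant. We claim that each $s$ with $w_s>0$ can be made to contribute $\gg n^\epsilon w_s$ to the left side of (\ref{th:ineq}), for some triple $(x_M,L_i,y_i)$. There are three cases.

\emph{Case 1: $w_s=1$ and $s$ is a cusp.} This is (\ref{bd:cusp}).

\emph{Case 2: $w_s=1$ and $s$ is not a cusp.} Choose a place of $k^{\sep}$ above $s$, and an element $\sigma\in\Gamma$ of its inertia group that is non-trivial on $k_1$. The specialization of $x$ at this place is fixed by $\rho(\sigma)$. So $\rho(\sigma)$ has order dividing $n_0$ and is induced by an automorphism of the specialized Kuga--Satake variety. Take any $M\in\mathcal M$, and let $z$ be the specialization of $x_M$. The automorphism gives a self-isogeny $u$ of $z$. On $\mathcal V_s$ it permutes the fibers of the lattices in $\mathcal M$, so $u\bL_z$ is at distance $\ll1$ from $\bL_z$. Take for $z_s$ the constant point $z$, with $j_s=1$. By (\ref{bd:elliptic}) and \eqref{bd:small}, $\theta_i(z_s)-\theta_i^\sharp(x_M)\gg n^\epsilon$ for some $i$.

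\emph{Case 3: $w_s\geq2$.} Choose $\gamma$, non-trivial on $k_1$, with $i_s(\gamma)=w_s$. It lies in the wild inertia group, so its order is a power of $p$. Since $|\mathcal M|$ is prime to $p$, it fixes some $M\in\mathcal M$. Lift $\gamma$ to an element $\sigma\in\Gamma$ of a wild inertia group above $s$, and set $u=\rho(\sigma)$. By \eqref{ar:equivariance}, $\sigma(x_M)=x_Mu$.

We have $\gamma(f)/f\equiv1\pmod{t^{w_s-1}}$ for all non-zero $f\in k'_s$. So the images of $x_M$ and $x_Mu$ in $\Ss(k'_s)$ are congruent modulo $t^{w_s-1}$. By (\ref{sh:fixed}), there is a $u$-fixed point of $\Ss(k'_s)$ congruent to $x_M$ modulo $t^{j_s}$, with $j_s\gg w_s$. Let $z\in\Ss_\infty$ be its lift that is congruent to $x_M$ at every level.

Wild inertia acts trivially on $\overline{k'_s}{}^\times$ modulo principal units. So at each finite level that is normal in $G(\Zh)$, we have
\[
zu\equiv x_Mu=\sigma(x_M)\equiv x_M
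\]
modulo some positive power of $t$. By the uniqueness of lifts in (\ref{sh:toroidal}), $zu=z$. Thus $u$ has order dividing $n_0$ and is induced by an automorphism of $A_z$. Take for $z_s$ the image of $z$ in $\Ss_K(k'_s)$. Now (\ref{bd:elliptic}) and \eqref{bd:small} give a contribution $\gg j_sn^\epsilon$. The claim is proved.

Add the inequalities (\ref{th:ineq}) for the $2|\mathcal M|$ triples. By \eqref{bd:small}, (\ref{ar:main}) and \eqref{bd:hurwitz},
\[
n^\epsilon\sum_sw_s\ll\chi\ll g+1+\sum_sw_s.
\]
For large $n$ this forces $\chi\ll g+1$, and so $\deg x_M^*\omega\ll g+1$.

The monodromy group of $x_M$ on $C'$ is $\Pi=\rho(\Aut(\overline k/k'))$. It is infinite, so $x_M$ is not constant. By (\ref{bd:finite}), $\Pi$ lies in one of finitely many conjugacy classes, depending only on $p$ and $g$. By hypothesis, $T$ is the orthogonal complement of $(\Lambda^p)^\Pi$. So the class of $\Pi$ determines the groups $T^\vee/T$ and $\Hom(T,\Q/\Z)^\Pi$, one of which has an element of order $n$.

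It remains to see that these groups are finite, for each class that occurs. The first has order $D$. Each $\ell$-primary part of the second is finite, because $T\otimes\Q_\ell$ has no invariants. By a theorem of Cadoret--Hui--Tamagawa \cite[Theorem 1.3]{CHT}, for large $\ell$ the geometric monodromy invariants of $\End H^1(A,\F_\ell)$ lift to $\Z_\ell$. For odd $\ell\nmid D$, the $\ell$-part of $T$ is a self-dual direct summand of the $\Pi$-module $\End H^1(A,\Z_\ell)$. So the $\ell$-primary part of $\Hom(T,\Q/\Z)^\Pi$ vanishes for large $\ell$.
\end{proof}

\section{The uniform Tate conjecture}\label{sec:k3}

\subsection{}\label{k3:period}
The primitive lattice of a K3 surface of degree $2d$ is, up to sign, $U^{\oplus2}\oplus E_8^{\oplus2}\oplus\langle2d\rangle$. It embeds primitively in $U^{\oplus2}\oplus E_8^{\oplus3}\subset\Lambda$. By \cite[Theorem 5]{MP15} and the functoriality of integral models \cite{MP16}, there is a quasi-finite period map from the orientation cover of the moduli stack of primitively polarized K3 surfaces of degree $2d$ to $[\Ss_\infty/G(\Zh)]$.

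This map descends to the moduli stack itself. Indeed, over $\C$, the map and its composite with the deck transformation classify the same variation of Hodge structure, with opposite orientations. A reflection in the last copy of $E_8$ is an isomorphism between them, and it is a descent datum. It is defined over $\Q$, since its \'etale realization is, and it extends over $\Z_{(p)}$ by normality.

Let $X$ be a K3 surface over a field $k$ of characteristic $p$. Set $\NS=\Pic(X_{k^{\sep}})$, and choose a primitive ample class in $\NS^\Gamma$. We obtain a $k$-point $(x,\rho)$ of $[\Ss_\infty/G(\Zh)]$. By \cite[Theorem 3]{MP15}, $T=P(x)^\perp$ is identified $\Gamma$-equivariantly with the orthogonal complement of $\NS$ in $H^2(X_{k^{\sep}},\Zh(1))$. By Poincar\'e duality and the Kummer sequence,
\begin{equation}\label{k3:groups}
\Hom(T,\Q/\Z)\qquad\text{and}\qquad T^\vee/T
\end{equation}
are the prime-to-$p$ parts of $\Br(X_{k^{\sep}})$ and of $\NS^\vee/\NS$. If $x$ is supersingular, then so is $A_x$, and $T=0$ by (\ref{sh:facts})(1).

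\begin{lem}\label{k3:invariants}
Suppose that $k$ is the function field of a curve, and that $x$ is neither constant nor supersingular. Then no open subgroup of $\Gamma$ fixes a non-zero vector of $T$.
\end{lem}
\begin{proof}
Fix $\ell\neq p$, and set $T_\ell=T\otimes\Q_\ell$. We may replace $k$ by any finite extension, so we assume that $x$ lies over $\Ss(k)$. It suffices to show that $T'=T_\ell^\Gamma$ vanishes.

First, $T'\neq T_\ell$. Otherwise $\Gamma$ acts on $H^1(A_x,\Q_\ell)$ through $\pm1$, and after an extension it acts trivially. By the Lang--N\'eron theorem, $A_x$ is then isogenous to a constant abelian variety. So $x^*\bL[1/p]$ is a constant isocrystal. The description in (\ref{sh:slopes}) shows that all its split lattices are constant. Hence $x^*\bL$ is constant and $\deg x^*\omega\leq0$. This is impossible for non-constant $x$.

Spread out $X$ and $x$ over a variety $U$ over a finite field, fibered in affine curves that are complements of a relative \'etale divisor in a smooth proper family. Let $\mathbf G$ be the Zariski closure of the image of $\pi_1(U)$ on $T_\ell$. After a finite extension at the outset, we may assume that it is connected. It is reductive, since $H^1(A_x,\Q_\ell)$ is semisimple \cite{Zar}. The image of $\Gamma$ is normal in that of $\pi_1(U)$, so $T_\ell=T'\oplus T''$ as a representation of $\mathbf G$. By tame specialization, $T'$ is the space of geometric invariants on every fiber of $U$.

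Let $\mathrm{Fr}$ be the Frobenius at a closed point of $U$. Consider the fiber through this point, as a curve over the residue field of the point. The $L$-function of $T_\ell$ on it has rational coefficients. By Deligne's weight bounds \cite{Del}, its denominator in lowest terms is given by $H^2_c=T'(-1)$. So the characteristic polynomial of $\mathrm{Fr}$ on $T'$ is rational.

For a K3 surface over a finite field, the eigenvalues of Frobenius on $H^2(\Q_\ell(1))$ that are not roots of unity are all conjugate over $\Q$ \cite[Theorem 1]{Tae}. In our case the only root of unity that can occur on $T_\ell$ is $1$, because the eigenvalues do not depend on $\ell$ and $\mathrm{Fr}$ is trivial modulo $4$. So one of the following holds:
\begin{enumerate}
\item $\mathrm{Fr}$ is unipotent on $T'$;
\item every eigenvalue of $\mathrm{Fr}$ on $T''$ is either $1$ or an eigenvalue on $T'$.
\end{enumerate}
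Both conditions are Zariski closed. By Chebotarev's theorem, one of them holds on all of $\mathbf G$. Under (2), $\Gamma$ acts unipotently on $T_\ell$, and hence trivially, which we have excluded. Under (1), $\mathbf G$ acts trivially on $T'$. Then $T'\subset P(x)\otimes\Q_\ell$ by (\ref{sh:facts})(1), and so $T'=0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:brauer} and~\ref{thm:geometric}]
We first bound the $\Gamma$-invariants of the two groups \eqref{k3:groups}. We may assume that $x$ is not supersingular.

In Theorem~\ref{thm:geometric}, the curve and $X$ are defined over an algebraically closed field of finite transcendence degree. Extending an algebraically closed field of constants does not change the image of $\Gamma$, so we may take the constants to be $\kappa$. Since $X$ is non-isotrivial and the period map is quasi-finite, $x$ is not constant. The bound follows from (\ref{k3:invariants}) and (\ref{bd:main}).

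Now let $k$ be finitely generated. The point $x$ lies over $\Ss(k_2)$, for an extension $k_2/k$ of degree at most $n_0$. Suppose first that its image in $\Ss$ is not a closed point. Fix a transcendence basis $t_1,\dots,t_m$ of $k$, and let $\kappa_i\subset\overline k$ be the algebraic closure of $\F_p(t_j:j\neq i)$. Then $k\kappa_i$ is a function field in one variable over $\kappa_i$, whose genus does not depend on $X$. Since $\bigcap_i\kappa_i=\overline\F_p$, the point $x$ is non-constant over some $\kappa_i$. The previous case bounds the invariants under the Galois group of $k\kappa_i$, and hence those under $\Gamma$.

Suppose instead that the image is a closed point. Then $x$ comes from a point of $\Ss$ over the constant field of $k_2$, which is a finite field of size bounded in terms of $k$. There are finitely many such points. So the monodromy group $\Pi$ over $k_2$ lies in one of finitely many conjugacy classes. By (\ref{sh:facts})(1), $T$ is the orthogonal complement of $(\Lambda^p)^\Pi$. So the class determines the $\Pi$-invariants of the groups \eqref{k3:groups}. These are finite by \cite{SZ}.

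The remaining deductions are formal, and are the same in all cases. The group $\Gamma$ acts on $\NS$ through a finite subgroup of $\mathrm{GL}(\NS)$, whose order $n_1$ is absolutely bounded. So $H^1(\Gamma,\NS)$ has bounded order. The group $\NS^\Gamma/\Pic(X)$ embeds in the kernel of $\Br(k)\to\Br(X)$. It is killed by $24$, the degree of the zero-cycle $c_2(X)$, so it has bounded order too.

By the Hochschild--Serre spectral sequence, $\Br(X)/\operatorname{im}\Br(k)$ is an extension of a subgroup of $\Br(X_{k^{\sep}})^\Gamma$ by a subgroup of $H^1(\Gamma,\NS)$. This bounds its prime-to-$p$ part. Next, $n_1(\NS^\Gamma)^\vee$ is contained in $(\NS^\vee)^\Gamma$. So the bound for $(T^\vee/T)^\Gamma$ bounds the prime-to-$p$ part of $\disc(\NS^\Gamma)$, and hence that of $\disc\Pic(X)$. This proves Theorem~\ref{thm:brauer} and its geometric form.

Finally, let $n$ be prime to $p$, and factor the cycle class map as
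\[
\Pic(X)/n\to\NS^\Gamma/n\to(\NS/n)^\Gamma\to H^2_{\text{\'et}}(X_{k^{\sep}},\mu_n)^\Gamma.
\]
The kernel and cokernel of the first map have order at most $[\NS^\Gamma:\Pic(X)]$. The second map is injective, with cokernel $H^1(\Gamma,\NS)[n]$. By the Kummer sequence the third is injective, and its cokernel embeds in $\Br(X_{k^{\sep}})^\Gamma[n]$. All these groups have order bounded independently of $X$ and $n$.
\end{proof}

\begin{thebibliography}{AGHMP}
\bibitem[Amb]{Amb} E. Ambrosi, \emph{A uniform open image theorem for $\ell$-adic representations in positive characteristic}, arXiv:1711.06132.
\bibitem[AGHMP]{AGHMP} F. Andreatta, E. Goren, B. Howard and K. Madapusi Pera, \emph{Faltings heights of abelian varieties with complex multiplication}, Ann. of Math. 187 (2018).
\bibitem[BST]{BST} B. Bakker, A. N. Shankar and J. Tsimerman, \emph{Finiteness of function field-valued points on exceptional Shimura varieties}, arXiv:2511.18206.
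\bibitem[BT]{BT} B. Bakker and J. Tsimerman, \emph{$p$-torsion monodromy representations of elliptic curves over geometric function fields}, Ann. of Math. 184 (2016).
\bibitem[BZ]{BZ} J. H. Bruinier and S. Zemel, \emph{Special cycles on toroidal compactifications of orthogonal Shimura varieties}, arXiv:1912.11825.
\bibitem[CC]{CC} A. Cadoret and F. Charles, \emph{A remark on uniform boundedness for Brauer groups}, Algebr. Geom. 7 (2020).
\bibitem[CHT]{CHT} A. Cadoret, C.-Y. Hui and A. Tamagawa, \emph{Geometric monodromy -- semisimplicity and maximality}, Ann. of Math. 186 (2017).
\bibitem[Cha]{Cha} F. Charles, \emph{The Tate conjecture for K3 surfaces over finite fields}, Invent. Math. 194 (2013).
\bibitem[dJ]{dJ} A. J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).
\bibitem[Del]{Del} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
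\bibitem[EGT]{EGT} P. Engel, F. Greer and S. Tayou, \emph{Mixed mock modularity of special divisors}, arXiv:2301.05982.
\bibitem[Gre]{Gre} M. J. Greenberg, \emph{Rational points in Henselian discrete valuation rings}, Publ. Math. IH\'ES 31 (1966).
\bibitem[Ito]{Ito} K. Ito, \emph{Finiteness of Brauer groups of K3 surfaces in characteristic 2}, arXiv:1704.06232.
\bibitem[Kat]{Kat} N. M. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).
\bibitem[Ked04]{Ked04} K. S. Kedlaya, \emph{Full faithfulness for overconvergent $F$-isocrystals}, in Geometric aspects of Dwork theory, de Gruyter, 2004.
\bibitem[Ked07]{Ked07} K. S. Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals I}, Compos. Math. 143 (2007).
\bibitem[KMP]{KMP} W. Kim and K. Madapusi Pera, \emph{2-adic integral canonical models}, Forum Math. Sigma 4 (2016); erratum, ibid. 8 (2020).
\bibitem[Kis10]{Kis10} M. Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).
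\bibitem[Kis17]{Kis17} M. Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. 30 (2017).
\bibitem[Kud]{Kud} S. Kudla, \emph{Central derivatives of Eisenstein series and height pairings}, Ann. of Math. 146 (1997).
\bibitem[KM]{KM} S. Kudla and J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).
\bibitem[Lan]{Lan} S. G. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
\bibitem[LS]{LS} C. D. Lazda and A. N. Skorobogatov, \emph{Boundedness of the $p$-primary torsion of the Brauer groups of K3 surfaces}, arXiv:2407.07989.
\bibitem[LMS]{LMS} M. Lieblich, D. Maulik and A. Snowden, \emph{Finiteness of K3 surfaces and the Tate conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
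\bibitem[MP15]{MP15} K. Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201 (2015).
\bibitem[MP16]{MP16} K. Madapusi Pera, \emph{Integral canonical models for Spin Shimura varieties}, Compos. Math. 152 (2016).
\bibitem[MP19]{MP19} K. Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
\bibitem[Mau]{Mau} D. Maulik, \emph{Supersingular K3 surfaces for large primes}, Duke Math. J. 163 (2014).
\bibitem[NO]{NO} N. Nygaard and A. Ogus, \emph{Tate's conjecture for K3 surfaces of finite height}, Ann. of Math. 122 (1985).
\bibitem[OS]{OS} M. Orr and A. N. Skorobogatov, \emph{Finiteness theorems for K3 surfaces and abelian varieties of CM type}, Compos. Math. 154 (2018).
\bibitem[Saj]{Saj} F. Sajadi, \emph{Frey--Mazur theorem for semistable elliptic curves over function fields}, arXiv:2610.21529.
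\bibitem[Sch]{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem[Ser]{Ser} J.-P. Serre, \emph{Local fields}, Graduate Texts in Math. 67, Springer, 1979.
\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.
\bibitem[Sha]{Sha} I. R. Shafarevich, \emph{On the arithmetic of singular K3-surfaces}, in Algebra and analysis (Kazan, 1994), de Gruyter, 1996.
\bibitem[SZ]{SZ} A. N. Skorobogatov and Yu. G. Zarhin, \emph{A finiteness theorem for the Brauer group of K3 surfaces in odd characteristic}, Int. Math. Res. Not. (2015).
\bibitem[Sun]{Sun} X. Sun, \emph{Remarks on semistability of $G$-bundles in positive characteristic}, Compositio Math. 119 (1999).
\bibitem[Tae]{Tae} L. Taelman, \emph{K3 surfaces over finite fields with given $L$-function}, Algebra Number Theory 10 (2016).
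\bibitem[VA]{VA} A. V\'arilly-Alvarado, \emph{Arithmetic of K3 surfaces}, in Geometry over nonclosed fields, Springer, 2017.
\bibitem[Zar]{Zar} Yu. G. Zarhin, \emph{Endomorphisms of Abelian varieties over fields of finite characteristic}, Izv. Akad. Nauk SSSR Ser. Mat. 39 (1975).
\bibitem[Zin]{Zin} T. Zink, \emph{On the slope filtration}, Duke Math. J. 109 (2001).
\end{thebibliography}

\end{document}
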